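\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\begin{document}

\begin{center}
{\Large Does Euclidean lattice quantum field theory remain causal\\[2mm]
when continued into Minkowski space?}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
We ask whether the inverse Wick rotation, performed before the continuum limit, turns a Euclidean lattice theory into a local theory in Minkowski space. We prove that it does, up to exponentially small errors. At energies below a fixed fraction of the cutoff, the real-time $n$-point functions commute outside the Minkowski light cone with an error $e^{-cr/a}$, where $r$ is the separation and $a$ is the lattice spacing. The result holds for Wilson's theory with any compact gauge group, in any dimension and at any coupling. The constants depend on neither the coupling nor the group, and no mass gap is assumed. Free fields show that the cone cannot be narrowed and that the restriction on the energy cannot be removed.
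\end{abstract}

\section{Introduction}

Wilson's lattice \cite{Wilson} is the standard way to define a gauge theory beyond perturbation theory, and it defines the theory in Euclidean space. Kosyakov, Popov and Vronski{\u\i} \cite{KPV} have recently argued that the inverse Wick rotation cannot carry such a theory to Minkowski space while $a$ is finite. Their reason is that finite differences act as a nonlocal form factor, which grows on the arc joining the two contours of integration.

Two questions are involved here. The first is whether the correlation functions have a continuation to real time. They do, and this is known. The transfer matrix $T$ is positive \cite{Creutz,Luscher,OSeiler}, and Fredenhagen \cite{Fredenhagen} excluded its zero eigenvalues, so $H=-a^{-1}\log T$ generates a unitary evolution. The argument of \cite{KPV} is applied to terms of the action and does not touch this construction. A naive rotation of the Wilson action itself does fail to be unitary \cite{KW}.

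The second question is whether the continued theory is local, and here the concern of \cite{KPV} is a real one. The logarithm of $T$ is not a sum of finite-range terms, so the Lieb--Robinson bound \cite{LR} does not apply directly. Barata and Fredenhagen \cite{BF} had to build their lattice scattering theory without locality, relying on a mass gap and cluster estimates. In the continuum, locality is deduced from Euclidean invariance \cite{OS}, which the lattice lacks. Reflection positivity in coordinate and diagonal planes \cite{FILS} has lately been used to prove rotational invariance of continuum limits \cite{Qiu,Spin,Phi4}. We use the same planes and claim no priority for the idea that they force isotropy. Those works, however, concern Euclidean functions in a limit. We know of no earlier bound that confines real-time commutators to the light cone at finite $a$ and arbitrary coupling.

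Below we prove such a bound for all $n$-point functions of any state that is reflection positive in these planes (Theorem~\ref{main}). We then show that every translation-invariant Gibbs state of Wilson's theory is of this kind (Theorem~\ref{wilson}). It follows that, for smooth test functions, the violation of causality vanishes to all orders in $a$. Finally we return to the two-dimensional free field of \cite{KPV} to see what cannot be improved.

\section{${\mathbb E}_{d+1}$ vs ${\mathbb R}_{1,d}$}

\subsection{The continuation and the result}

We put $a=1$. Sites are $x=(x_0,\vec x)\in{\mathbb Z}^{d+1}$, $d\ge1$, and $|\cdot|$ is the Euclidean norm. An \emph{observable} is a bounded function of finitely many site or link variables, gauge invariant if there is a gauge group. Its support is the set of sites involved, and $\tau_y$ translates it by $y$.

A \emph{mirror} is a hyperplane $x_\mu=c$ with $2c\in{\mathbb Z}$, or $x_\mu\pm x_\nu=c$ with $c\in{\mathbb Z}$. We call a probability measure \emph{reflection positive} if, for every mirror, it is invariant under the reflection $\vartheta$ and
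\[
\langle\overline{\vartheta F}\,F\rangle\ge0
\]
for all $F$ supported in one of the two closed half-spaces. Such a measure is translation invariant.

Recall the standard construction \cite{OSeiler,GJ}. Let $v$ be one of the vectors $\pm e_\mu$, $\pm e_\mu\pm e_\nu$. The form $\langle\overline{\vartheta F}G\rangle$ on observables supported in $v\cdot x\ge0$ defines a Hilbert space ${\cal H}_v$. Translations orthogonal to $v$ act on it unitarily. The translation by $v$ acts as a self-adjoint contraction $T_v$, which is nonnegative because of the mirror through $v/2$. Hence, if $F$ is supported in $v\cdot x\le0$ and $G$ in $v\cdot x\ge0$, then for integers $k\ge0$ and lattice vectors $y\perp v$,
\begin{equation}
\langle F\,\tau_{kv+y}G\rangle=\int\lambda^k e^{ip\cdot y}\,d\nu(\lambda,p),
\qquad \|\nu\|\le\|F\|_\infty\|G\|_\infty .
\label{spectral}
\end{equation}
The complex measure $\nu$ is carried by the joint spectrum, and $\lambda=e^{-E}\in[0,1]$. For a coordinate mirror we take $p\in[-\pi,\pi]^d$.

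For $v=e_0$ we write $T=e^{-H}$, denote the spatial translations by $U(\vec x)=e^{i\vec x\cdot\vec P}$, and let $\Omega$ be the vacuum. An observable $A$ supported in $x_0=0$ acts by multiplication, with norm at most $\|A\|_\infty$. For such time-zero observables and $y_i=x_{i+1}-x_i$ with time components $y_i^0\ge1$,
\begin{equation}
\Bigl\langle\prod_{i=1}^n\tau_{x_i}A_i\Bigr\rangle
=\bigl(\Omega,A_1T^{y_1^0}U(\vec y_1)A_2\cdots T^{y_{n-1}^0}U(\vec y_{n-1})A_n\Omega\bigr).
\label{schwinger}
\end{equation}
Define $T^z$ for $\re z\ge0$ by the spectral theorem, setting it to zero on $\ker T$. The right side of (\ref{schwinger}) is then bounded and holomorphic for $\re y_i^0>0$. It is the only continuation with these properties, since a bounded holomorphic function on a half-plane that vanishes at the positive integers is zero. Its boundary values are the vacuum expectations of the real-time fields
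\[
A(t,\vec x)=e^{itH}U(\vec x)AU(-\vec x)e^{-itH},\qquad e^{itH}=T^{-it}.
\]
This is the inverse Wick rotation at finite spacing.

Fix $1\le j<n$ and the positions $\vec x_1,\dots,\vec x_n$, and consider
\begin{equation}
\Delta=\bigl(\Omega,A_1(t_1,\vec x_1)\cdots
[A_j(t_j,\vec x_j),A_{j+1}(t_{j+1},\vec x_{j+1})]\cdots A_n(t_n,\vec x_n)\Omega\bigr).
\label{Delta}
\end{equation}
It is a function of the differences $u_i=t_{i+1}-t_i$.

\begin{theorem}\label{main}
Let $d\ge1$, $n\ge2$, $0<\delta<1$ and $K\ge1$. There are positive constants $E_0,\ell_1,c,C$, depending only on these four numbers, such that the following holds in every reflection positive state.

Let $R=|\vec x_{j+1}-\vec x_j|\ge1$ and $|\vec x_{i+1}-\vec x_i|\le KR$ for all $i$. Let the $A_i$ be time-zero observables supported in $|\vec x|\le\ell_1R$, with $\|A_i\|_\infty\le1$. Then for every $f\in L^1({\mathbb R}^{n-1})$,
\begin{equation}
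\Bigl|\int f\Delta\,du\Bigr|\le
C\Bigl(e^{-cR}\|f\|_1+\int_{u\notin{\cal S}}|f|\,du+\inf_{f_0\in{\cal B}}\|f-f_0\|_1\Bigr).
\label{bound}
\end{equation}
Here ${\cal S}=\{u:\ |u_j|\le(1-\delta)R,\ |u_i|\le KR\text{ for all }i\}$, and ${\cal B}$ consists of the integrable functions with Fourier transform supported in $[-E_0,E_0]^{n-1}$.
\end{theorem}

The second term in (\ref{bound}) is the part of $f$ that lies outside the spacelike region ${\cal S}$. The third is the part that transfers energies above $E_0$. All three terms are exponentially small in $R$ for a Gaussian packet of width $\sqrt R$ whose centre lies in $(1-\delta){\cal S}$ and whose carrier frequencies are at most $E_0/2$.

Let $\mathsf G$ be a closed subgroup of $U(N)$. Wilson's theory has link variables $V_e\in\mathsf G$, the Haar measure, and the weight $\prod_P\exp(\beta\re\tr V_P)$, where $V_P$ is the holonomy of the plaquette $P$. A measure is \emph{periodic} if it is invariant under a subgroup of translations of finite index.

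\begin{theorem}\label{wilson}
For every $\mathsf G$, $d$ and $\beta>0$, every periodic Gibbs measure of Wilson's theory is reflection positive. In particular, Theorem~\ref{main} applies to every limit of the measures on large tori.
\end{theorem}

To restore $a$, put $A_a(\varphi)=a^d\sum_{\vec x}\int dt\,\varphi(t,a\vec x)A(t/a,\vec x)$.

\begin{corollary}
Let $\varphi_1,\dots,\varphi_n\in C_c^\infty({\mathbb R}_{1,d})$, with the supports of $\varphi_j$ and $\varphi_{j+1}$ spacelike separated. Let the $A_i$ have norm at most $1$ and be supported in a ball of fixed radius in lattice units. Then for every $k$, as $a\to0$,
\[
\bigl(\Omega,A_{1,a}(\varphi_1)\cdots[A_{j,a}(\varphi_j),A_{j+1,a}(\varphi_{j+1})]\cdots A_{n,a}(\varphi_n)\Omega\bigr)=O(a^k),
\]
uniformly over all reflection positive states. The same holds for the norm of the commutator applied to any vector created from $\Omega$ by a fixed number of such fields.
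\end{corollary}

\begin{proof}
By compactness, one choice of $\delta$ and $K$ serves for all positions in the supports, and $R\ge{\rm const}/a$. For fixed positions, integration over the overall time gives $f(u)=a^{n-1}\tilde f(au)$. This function is supported in ${\cal S}$, and $\tilde f$ ranges over a bounded subset of $C_c^\infty$. The last term of (\ref{bound}) is the distance from $\tilde f$ to the functions with frequencies at most $E_0/a$, which is $O(a^k)$. The sum over positions has bounded total weight. Finally, the squared norm in the last assertion is a difference of two expectations of the form just estimated.
\end{proof}

The proof of Theorem~\ref{main} is a quantitative version of the use of Jost points in the continuum \cite{SW}. We show that the correlation of two distant clusters is, up to a small error, analytic in their relative time. Both orderings of the operators then continue to almost the same function.

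Throughout, \emph{negligible} means bounded by $Ce^{-cR}$. The constants $c,C>0$ may change from line to line. They never depend on the state or on the observables.

\subsection{The spectrum condition}

\begin{lemma}\label{cone}
In ${\cal H}_v$ with $v=\pm e_\mu$, the joint spectrum satisfies
\[
\sinh(E/2)\ge|\sin(p_\nu/2)|\qquad\text{for every }\nu\ne\mu .
\]
\end{lemma}

\begin{proof}
Take $v=e_\mu$. Let $Z$ be the normal contraction representing the translation by $e_\mu+e_\nu$, with spectral variable $z=\lambda e^{ip_\nu}$. Let $G$ be supported in $x_\mu\ge0$, and let $\sigma$ be the spectral measure of $Z$ in the corresponding vector. Translating $G$ along $e_\mu$ multiplies $\sigma$ by a power of $\lambda$, and the claim is trivial at $\lambda=0$. So we may assume that $G$ is supported in $x_\mu\ge|x_\nu|$.

Then $\overline{\vartheta G}$ and $G$ also lie on opposite sides of the mirror $x_\mu+x_\nu=0$. Applying (\ref{spectral}) to that mirror gives
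\[
\int z^k\bar z^l\,d\sigma
=\langle\overline{\vartheta G}\;\tau_{k(e_\mu+e_\nu)+l(e_\mu-e_\nu)}G\rangle
=\int s^ke^{il\phi}\,d\nu(s,\phi),
\]
with $0\le s\le1$. Therefore every $q$ that is holomorphic near the closed unit disc and has real Taylor coefficients obeys
\begin{equation}
\int|q|^2\,d\sigma\le\|G\|_\infty^2\,\sup_{[0,1]}|q|\;\sup_{|z|=1}|q|.
\label{two}
\end{equation}
For $0<r<1$ and $M>0$ choose
\[
q(z)=\cos\bigl(ML(rz)\bigr),\qquad L(z)=\log\frac{1+\sqrt z}{1-\sqrt z}.
\]
This is holomorphic because $L$ is odd in $\sqrt z$. The function $L$ is real on $[0,1)$, and $|\im L|<\pi/2$ in the disc. So (\ref{two}) yields
\[
\int\sinh^2\bigl(M\im L(rz)\bigr)\,d\sigma\le\|G\|_\infty^2\cosh(M\pi/2).
\]
Letting $M\to\infty$ shows that $|\im L(rz)|\le\pi/4$ almost everywhere. Since
\[
\tan|\im L(rz)|=\frac{2\sqrt{r\lambda}\,|\sin(p_\nu/2)|}{1-r\lambda},
\]
the limit $r\to1$ gives the claim.
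\end{proof}

We need only the following consequence. For $0<\kappa\le1$ there is $\gamma=\gamma(\kappa)\in[1,2]$, with $\gamma\to1$ as $\kappa\to0$, such that
\begin{equation}
|p_\nu|\le\gamma E\qquad\text{whenever }E\le\kappa .
\label{gamma}
\end{equation}

\subsection{Propagation of smallness}

The next lemma is our substitute for the identity theorem.

\begin{lemma}\label{small}
Let ${\cal D}\subset{\mathbb C}^m$ be open and connected, let $Q\subset{\cal D}\cap{\mathbb R}^m$ be a cube, and let ${\cal K}\subset{\cal D}$ be compact. Suppose that $\Phi$ is holomorphic on $R{\cal D}$ with $|\Phi|\le C$, and negligible on $RQ\cap{\mathbb Z}^m$. Then $\Phi$ is negligible on $R{\cal K}$. The new constants depend only on the old ones and on ${\cal D},Q,{\cal K}$.
\end{lemma}

\begin{proof}
We may assume that $R$ is large, $|\Phi|\le1$, and $|\Phi|\le e^{-cR}$ at the given points. For some fixed $b>0$ there is a lattice point $y$ such that the closed polydisc of radius $bR$ about $y$ lies in $R{\cal D}$ and has its real points in $RQ$.

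Put $M=\lfloor\epsilon R\rfloor$ with $\epsilon\le b/2$. Let $I_k$ be Lagrange interpolation in $z_k$ at the nodes $y_k+1,\dots,y_k+M$. For $|z_k-y_k|\le M$, the moduli of the basis polynomials add up to at most
\[
\sum_{l=1}^M\frac{(2M)^{M-1}}{(l-1)!\,(M-l)!}\le(4e)^M .
\]
Hermite's remainder formula on the circle of radius $bR$ gives $|(1-I_k)\Phi|\le2(4\epsilon/b)^M$. Since $1=I_1\cdots I_m+\sum_kI_1\cdots I_{k-1}(1-I_k)$, on the polydisc of radius $M$ we have
\[
|\Phi|\le(4e)^{mM}\bigl[e^{-cR}+2m(4\epsilon/b)^M\bigr].
\]
This is negligible for a small fixed $\epsilon$. Hadamard's three-circles theorem, applied on complex lines, carries negligibility along a finite chain of balls to every point of $R{\cal K}$. The number of balls is independent of $R$.
\end{proof}

\subsection{The round cone}

Lemma~\ref{cone} gives unit speed along the lattice axes. We now obtain it in every direction.

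\begin{lemma}\label{round}
For $0<\delta<1$ there are $\ell_0,m_0,C>0$, depending only on $d$ and $\delta$, with the following property. Let $\vec x\in{\mathbb Z}^d$ and $|\vec x|=R\ge1$. Let $F$ and $G$ have norm at most $1$ and be supported within spatial distance $\ell_0R$ of the time axis, with any extent in time. Define measures $\nu_{\vec y}$ on the circle by
\[
\langle F\,\tau_{(s,\vec y)}G\rangle=\int e^{isp_0}\,d\nu_{\vec y}(p_0),\qquad s\in{\mathbb Z}.
\]
Then $|\nu_{\vec x}|\{|p_0|\ge m\}\le Ce^{-(1-\delta)mR}$ for $0\le m\le m_0$.
\end{lemma}

\begin{proof}
The measures exist and have norm at most $1$, by the spectral theorem in $L^2$ of the state. Let $\psi$ be a Borel function with $|\psi|\le1$ that vanishes for $|p_0|<m$, and put $g(\vec y)=\int\psi\,d\nu_{\vec y}$. It suffices to bound $g(\vec x)$. After relabelling the axes we may assume $x_1=\max_k|x_k|$.

\emph{Constants.} Take a small $\varrho\in(0,\pi/6)$ with $\cos^d\varrho\ge3/5$. Let
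\[
\Gamma(\theta)=\log\bigl|\zeta+\sqrt{\zeta^2-1}\bigr|\ge0,\qquad
\zeta=\frac{1+\cos\varrho-2\cos\theta}{1-\cos\varrho}.
\]
On the cylinder ${\mathbb C}/2\pi{\mathbb Z}$ this function vanishes on $[-\varrho,\varrho]$, is harmonic elsewhere, and tends to infinity with $|\im\theta|$. Hence
\[
\eta=\max_{\im\theta=0}\Gamma\Big/\min_{|\im\theta|=Y}\Gamma
\]
is small for large $Y$. Having fixed $\varrho$ and $Y$, choose $\kappa$ so that $\gamma\tanh Y<1$, and then choose $\ell_0<(1-\gamma\tanh Y)/(8\sqrt d)$. Making these choices in this order, we can also ensure that
\begin{equation}
(1-\eta)^{d-1}\bigl(\sqrt{1-d\varrho^2}-2\ell_0\bigr)/\gamma\ge1-\delta .
\label{choice}
\end{equation}

\emph{Interpolants.} Let $\ell=\lfloor\ell_0R\rfloor$, and let $e$ be one of the $2d$ spatial unit vectors. For lattice points with $e\cdot\vec y\ge2\ell$, formula (\ref{spectral}) with $v=e$ gives
\[
g(\vec y)=\int\psi(p_0)\,e^{-E(e\cdot\vec y-2\ell)+i\vec p\cdot\vec y_\perp}\,d\nu .
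\]
Restricting this integral to $E\le\kappa$ defines an entire function $g_e$ on ${\mathbb C}^d$. By (\ref{gamma}) it has three properties.
\begin{itemize}
\item[(a)] $|g_e|\le1$ on $R{\cal D}_e$, where ${\cal D}_e=\{\vec z:\ e\cdot\re\vec z>2\ell_0+\gamma\|\im\vec z_\perp\|_1\}$.
\item[(b)] $|g_e-g|\le e^{-\kappa(e\cdot\vec y-2\ell)}$ at lattice points with $e\cdot\vec y\ge2\ell$.
\item[(c)] $|g_e|\le e^{-m(e\cdot\vec y-2\ell)/\gamma}$ at real points with $e\cdot\vec y\ge2\ell$.
\end{itemize}
For $e\perp e'$ the set ${\cal D}_e\cap{\cal D}_{e'}$ is convex and contains a real cube. By (a), (b) and Lemma~\ref{small}, $g_e-g_{e'}$ is negligible on $R$ times any compact subset of it.

\emph{One rotation.} Let $k\ge2$, and let $\vec y$ be real with $|\vec y|=R$ and
\[
(y_1,y_k)=r(\cos\theta_0,\sin\theta_0),\qquad|\theta_0|\le\pi/3,\qquad r\ge R/(2\sqrt d).
\]
Let $\vec z(\theta)$ be $\vec y$ with $\theta_0$ replaced by a complex $\theta$. For $q\in{\mathbb Z}$, let $e(q)$ be the unit vector at angle $q\pi/2$ in the $(1,k)$ plane, and consider the rectangle
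\[
\theta=q\pi/2+\alpha+i\alpha',\qquad|\alpha|\le\pi/3,\qquad|\alpha'|\le Y .
\]
There, with $\perp$ taken relative to $e(q)$,
\[
e(q)\cdot\re\vec z-\gamma\|\im\vec z_\perp\|_1
=r\cos\alpha\,(\cosh\alpha'-\gamma|\sinh\alpha'|)\ge\frac r2(1-\gamma\tanh Y).
\]
So $\vec z(\theta)/R$ stays in a fixed compact subset of ${\cal D}_{e(q)}$. On the overlap of neighbouring rectangles we therefore have
\[
|g_{e(q)}-g_{e(q+1)}|\le\epsilon_R:=C_0e^{-c_0R}.
\]
On the $q$th rectangle put
\[
w_q(\theta)=\log\max\bigl\{|g_{e(q)}(\vec z(\theta))|,\epsilon_R\bigr\}-\re(\theta-q\pi/2)^2 .
\]
This function is subharmonic. On a vertical side of the rectangle, the neighbouring function exceeds $w_q$ by at least $\pi^2/9-\pi^2/36-\log2>0$. Hence $w=\max_qw_q$ is subharmonic on the cylinder $|\im\theta|<Y$ and continuous up to its boundary. By (a), $w\le C_1:=Y^2+\log\max\{1,C_0\}$.

Write $u(\vec y)=\log\max\{|g_{e_1}(\vec y)|,\epsilon_R\}$, and let $u_*$ be the maximum of $u(\vec z(\alpha))$ over real $|\alpha|\le\varrho$. On $[-\varrho,\varrho]$ we have $w=w_0\le u_*\le C_1$. The maximum principle gives
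\[
w\le u_*+(C_1-u_*)\,\Gamma\Big/\min_{|\im\theta|=Y}\Gamma .
\]
Evaluating at $\theta_0$, we find
\begin{equation}
u(\vec y)\le(1-\eta)\max_{|\alpha|\le\varrho}u(\vec z(\alpha))+C.
\label{rotate}
\end{equation}

\emph{Iteration.} Start from $\vec x$ and apply (\ref{rotate}) for $k=2,\dots,d$ in turn. The first coordinate stays above $x_1\cos^d\varrho\ge3x_1/5$, so the conditions on $\theta_0$ and $r$ hold at every step. We end at a real point $\vec y$ with $y_1\ge R\sqrt{1-d\varrho^2}$ and
\[
u(\vec x)\le(1-\eta)^{d-1}u(\vec y)+C.
\]
For $m\le c_0$, property (c) and (\ref{choice}) give $u(\vec x)\le-(1-\delta)mR+C$. By (b), the same bound holds for $\log|g(\vec x)|$ if also $m\le\kappa/(2\sqrt d)$. For $d=1$ no rotation is needed, and (b) and (c) suffice.
\end{proof}

Apply Lemma~\ref{round} with $\delta/8$ in place of $\delta$, and let $\ell_0,m_0$ denote the resulting constants. The entire function $h(s)=\int_{|p_0|<m_0}e^{isp_0}d\nu_{\vec x}$ then satisfies
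\begin{equation}
\begin{gathered}
|\langle F\,\tau_{(s,\vec x)}G\rangle-h(s)|\le Ce^{-cR}\qquad(s\in{\mathbb Z}),\\
|h(s)|\le C\qquad\bigl(|\im s|\le(1-\delta/4)R\bigr).
\end{gathered}
\label{jost}
\end{equation}
Indeed, with $b=(1-\delta/4)R$ we have $|h|\le1+C\int_0^{m_0}b\,e^{bm-(1-\delta/8)mR}dm\le C$.

\subsection{Proof of Theorem~\ref{main}}

Fix an even Schwartz function $\chi_0$ whose Fourier transform equals $1$ on $[-2,2]$ and vanishes outside $[-3,3]$. For $E_0\le1$ and $\epsilon>0$ put
\[
\chi_\epsilon(u)=E_0\,\chi_0(E_0u)\,e^{-\epsilon u^2/R}.
\]
This function is entire. With a constant independent of $E_0$ and $\epsilon$,
\begin{equation}
\|\chi_\epsilon\|_1\le C,\qquad
|\chi_\epsilon(u+iy)|\le C\exp\bigl(3E_0|y|+\epsilon(y^2-u^2)/R\bigr).
\label{chi}
\end{equation}

Let $\vec x=\vec x_{j+1}-\vec x_j$, $A=A_j$, $B=U(\vec x)A_{j+1}U(-\vec x)$ and $W=\lceil R\rceil$. Define the contractions
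\begin{align*}
X_+(s)&=T^WA\,T^sB\,T^WU(\vec x),&&0\le\re s\le W,\\
X_-(s)&=T^{W+s}B\,T^{-s}A\,T^{W+s}U(\vec x),&&-W\le\re s\le0 .
\end{align*}
They are holomorphic inside these strips and strongly continuous up to the boundary. At $s=-iu$,
\begin{equation}
X_+-X_-=T^W\,[A_j(0,\vec0),A_{j+1}(u,\vec x)]\,e^{iuH}U(\vec x)\,T^W .
\label{comm}
\end{equation}
For contractions $S_i$, $i\ne j$, put
\begin{gather*}
\Phi_\pm(s)=\bigl(\Omega,A_1S_1\cdots A_{j-1}S_{j-1}X_\pm(s)S_{j+1}A_{j+2}\cdots S_{n-1}A_n\Omega\bigr),\\
\Xi=\int\chi_\epsilon(u_j-u)\,\bigl[\Phi_+(-iu)-\Phi_-(-iu)\bigr]\,du .
\end{gather*}
The quantity $\Xi$ is a bounded multilinear function of the $S_i$. We assume $|u_j|\le(1-\delta)R$ and choose $\ell_1=\ell_0/(n\sqrt d+1)$.

\emph{Step 1: the other operators form two Euclidean clusters.}
Let $S_i=T^{y_i^0}U(\vec y_i)$, where $y_i$ is a lattice vector with $y_i^0\ge R$ and $\|\vec y_i\|_\infty\le\ell_1R$.

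Let $F$ be the product of $A_j$ at the origin, $A_{j-1}$ at $-We_0-y_{j-1}$, $A_{j-2}$ at $-We_0-y_{j-1}-y_{j-2}$, and so on. Let $G$ be the product of $A_{j+1}$ at the origin, $A_{j+2}$ at $We_0+y_{j+1}$, and so on. These satisfy the hypotheses of Lemma~\ref{round}. By (\ref{schwinger}),
\[
\Phi_\pm(s)=\langle F\,\tau_{(s,\vec x)}G\rangle\qquad\text{for integers }s\text{ with }0<\pm s<W .
\]
By (\ref{jost}), $\Phi_\pm-h$ is negligible at these integers. It is bounded on the rectangle $0\le\pm\re s\le R$, $|\im s|\le(1-\delta/4)R$. Lemma~\ref{small} gives a constant $c_1\in(0,1]$ such that
\begin{equation}
|\Phi_\pm-h|\le Ce^{-c_1R}\quad\text{for }\re s=\pm\delta R/4,\ \ |\im s|\le(1-\delta/2)R .
\label{side}
\end{equation}

Take $\epsilon=c_1$ and $E_0\le\epsilon\delta/8$. By (\ref{chi}), the part of $\Xi$ with $|u|>(1-\delta/2)R$ is negligible. In the remaining part write $\Phi_+-\Phi_-=(\Phi_+-h)-(\Phi_--h)$. For each sign, replace the segment of integration by the other three sides of the rectangle whose far side is the segment in (\ref{side}). By (\ref{chi}) and (\ref{side}), the integrand is at most
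\[
Ce^{-3\epsilon\delta^2R/32}\ \text{ on the two short sides},\qquad
Ce^{5\epsilon\delta^2R/32-c_1R}\ \text{ on the far side}.
\]
Thus $\Xi$ is negligible, with constants independent of $E_0$.

\emph{Step 2: the other operators are moved to their true positions.}
For $\zeta=(\zeta^0,\vec\zeta)\in{\mathbb C}^{d+1}$ let
\[
S(\zeta)={\bf1}_{\{H\le1\}}\,e^{-\zeta^0H+i\vec\zeta\cdot\vec P}.
\]
By (\ref{gamma}), this entire function is a contraction on the convex cone $\re\zeta^0>2\|\im\vec\zeta\|_1$. If $\vec\zeta\in{\mathbb Z}^d$ and $\re\zeta^0>0$, it differs from $T^{\zeta^0}U(\vec\zeta)$ by at most $e^{-\re\zeta^0}$ in norm.

With $S_i=S(\zeta_i)$, the quantity $\Xi$ is bounded and holomorphic on the product of these cones. By Step 1 it is negligible at the lattice points of a cube of size proportional to $R$. Lemma~\ref{small} makes it negligible for
\[
\re\zeta_i^0=R,\qquad|\im\zeta_i^0|\le(K+5\sqrt n)R,\qquad
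\vec\zeta_i\ \text{real},\quad|\vec\zeta_i|\le KR .
\]
For these $\zeta_i^0$ and $S_i=T^{\zeta_i^0}U(\vec x_{i+1}-\vec x_i)$ we conclude that $|\Xi|\le Ce^{-c_2R}$. Again the constants are independent of $E_0$.

\emph{Step 3: the other operators are rotated to real time.}
Let $\Delta_1$ be the convolution of $\Delta$ with $\chi_\epsilon$ in the variable $u_j$. In the remaining variables it is bounded and holomorphic for $\im u_i>0$, and continuous up to the boundary. By (\ref{comm}) it equals the $\Xi$ of Step 2 when $u_i=i\zeta_i^0$ for $i\ne j\pm1$ and $u_i=i(\zeta_i^0+W)$ for $i=j\pm1$. So $|\Delta_1|\le Ce^{-c_2R}$ on certain lines $\im u_i=b_i\le3R$, provided all $|\re u_i|\le(K+5\sqrt n)R$.

Put
\[
\epsilon'=\frac{c_2}{36n},\qquad E_0=\min\{\epsilon\delta/8,\epsilon'\},\qquad
\chi(u)=\chi_\epsilon(u_j)\prod_{i\ne j}\chi_{\epsilon'}(u_i).
\]
Let $u\in{\cal S}$. In $(\chi*\Delta)(u)$ shift each integration variable $u_i'$, $i\ne j$, to the line $\im u_i'=b_i$. By (\ref{chi}), the kernel on these lines is at most
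\[
C\exp\Bigl(18n\epsilon'R-\frac{\epsilon'}R\sum_{i\ne j}(u_i-\re u_i')^2\Bigr).
\]
The region where some $|u_i-\re u_i'|$ exceeds $5\sqrt nR$ contributes a negligible amount, since $25>18$. On the rest, $|\Delta_1|\le Ce^{-c_2R}$ and $18n\epsilon'=c_2/2$. Hence
\begin{equation}
|(\chi*\Delta)(u)|\le Ce^{-cR}\qquad\text{for all }u\in{\cal S}.
\label{filtered}
\end{equation}
For $n=2$, Steps 2 and 3 are empty, and (\ref{filtered}) is Step 1.

\emph{Step 4: the filter is removed.}
The Fourier transform of $\chi_\epsilon$ is a function equal to $1$ on $[-2E_0,2E_0]$, convolved with a normalized Gaussian of variance $2\epsilon/R$. So $1-\hat\chi_\epsilon$ and its derivative are negligible on $[-3E_0/2,3E_0/2]$.

Take a Schwartz function $\sigma$ such that $\hat\sigma$ is supported in this interval and equals $1$ on $[-E_0,E_0]$. Then
\[
\|\sigma-\sigma*\chi_\epsilon\|_1\le C\|\hat\sigma(1-\hat\chi_\epsilon)\|_{H^1}\le Ce^{-cR},
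\]
and likewise for $\epsilon'$. Treating one variable at a time, we get $\|f_0-f_0*\chi\|_1\le Ce^{-cR}\|f_0\|_1$ for $f_0\in{\cal B}$. Consequently
\[
\|f-f*\chi\|_1\le C\Bigl(e^{-cR}\|f\|_1+\inf_{f_0\in{\cal B}}\|f-f_0\|_1\Bigr).
\]
Now write $\int f\Delta=\int f\,(\chi*\Delta)+\int(f-f*\chi)\Delta$. Use (\ref{filtered}) on ${\cal S}$, the bound $|\chi*\Delta|\le C$ outside ${\cal S}$, and $|\Delta|\le2$. This gives (\ref{bound}).\qed

\subsection{Proof of Theorem~\ref{wilson}}

A diagonal mirror does not cut an ordinary torus in two, so the usual finite-volume proof of reflection positivity is unavailable. For three-dimensional $O(N)$ spin models this difficulty was overcome in \cite[Proposition 7.2]{Spin}. That proof also uses the fact that two layers determine a Gibbs state. We combine this fact with an entropy comparison of the kind used in \cite{GKS}.

\begin{lemma}\label{layers}
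Two Gibbs measures of Wilson's theory that agree on the links of a coordinate slab $k\le x_\mu\le k+1$ are equal.
\end{lemma}

\begin{proof}
Suppose that they agree on $0\le x_0\le m$, with $m\ge1$. We show that they agree on $-1\le x_0\le m$. The lemma then follows by iteration in both directions.

Choose finitely many links $e$ in the plane $x_0=0$ and substitute $V_e\to g_eV_e$. The Gibbs property gives
\[
\langle F(V)\rangle=\langle F(gV)\,e^{S(V)-S(gV)}\rangle ,
\]
where $S$ is the action. The exponent consists of terms inside the slab and of $\beta\sum_e\re\tr[(g_e-1)w_e]$. Here $w_e$ is the holonomy of the plaquette below $e$, beginning with $V_e$. The terms inside the slab can be absorbed into $F$. Hence
\[
\Bigl\langle F'\prod_ee^{\beta\re\tr[(g_e-1)w_e]}\Bigr\rangle
\]
is the same for both measures, for every continuous local function $F'$ of the slab.

All character coefficients of $e^{\beta\re\tr w}$ are strictly positive, because every irreducible representation occurs in a tensor product of copies of the defining one and its conjugate. By the Peter--Weyl theorem, the functions $w\mapsto e^{\beta\re\tr gw}$ span a dense subspace of $C(\mathsf G)$. So the joint law of the slab and the $w_e$ is the same for both measures.

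Gibbs measures are invariant under gauge transformations at finitely many sites. Using sites in $x_0=-1$, we see that the links joining the planes $x_0=-1$ and $x_0=0$ are independent Haar variables, independent of the slab and of the $w_e$. The links in the plane $x_0=-1$ are functions of all these variables.
\end{proof}

\begin{lemma}\label{fold}
Let $\mu$ be a periodic Gibbs measure and $\Pi$ a mirror. There are arbitrarily thick slabs bounded on one side by $\Pi$ with the following property. Some periodic Gibbs measure agrees with $\mu$ on the slab, and is invariant and positive under the reflection in $\Pi$.
\end{lemma}

\begin{proof}
Let $\Pi_k$, $k\in{\mathbb Z}$, be the translates of $\Pi$ by the multiples of a long normal vector that is a period of $\mu$.

We first remove the interactions across the $\Pi_k$. If a link crosses one of these mirrors, write its variable as the product of two half-link variables, each with Haar measure. Every plaquette cut by a mirror then has weight $\exp(\beta\re\tr V_+V_-^{-1})$, where $V_+$ and $V_-$ are parallel transports along paths that are mirror images.

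This weight is a finite product of factors $\exp[b\,v(V_+)v(V_-)]$ with $0<b\le1/9$, where $v$ is the real or imaginary part of a matrix entry. Introduce independent uniform signs $\xi_1,\xi_2,\dots$ and put
\[
k_\xi(V)=1+\sum_{l\ge1}\xi_l\,(b^l/l!)^{1/2}\,v(V)^l\in[\tfrac12,\tfrac32].
\]
The factor is the mean of $k_\xi(V_+)k_\xi(V_-)$. Regard the signs as new variables located on the mirror and fixed by the reflection.

The extended system has compact spin spaces and a continuous periodic action of finite range. Each term of the action belongs to one closed slab between consecutive mirrors. Sampling the new variables from their conditional law extends $\mu$ to a periodic Gibbs measure $\tilde\mu$. Conversely, forgetting them maps Gibbs measures to Gibbs measures.

Let $\Lambda$ be a large cell of a lattice of periods of $\mu$ parallel to $\Pi$. Consider the column of variables whose positions project orthogonally into $\Lambda$. Within the column, let $X_k$ be the variables in the closed slab between $\Pi_k$ and $\Pi_{k+1}$, and $Y_k$ those on $\Pi_k$. Let $\mathsf S$ denote entropy relative to the a priori measure. By subadditivity across columns and strong subadditivity along a column, the entropy of $\tilde\mu$ per column and per slab is at most
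\[
s_\Lambda=\mathsf S(X_0)-\mathsf S(Y_0).
\]

Now fold. Draw $X_0$ from $\tilde\mu$. Given $X_k$, let $X_{k+1}$ be the mirror image in $\Pi_{k+1}$ of a copy of $X_k$ that is conditionally independent given $Y_{k+1}$. Proceed in the same way in the other direction. This Markov chain is invariant under the reflection in every $\Pi_k$. Its entropy per slab is exactly $s_\Lambda$, because $\mathsf S(Y_0)=\mathsf S(Y_1)$. The two sides of $\Pi$ are conditionally independent mirror copies, so the chain is positive under the reflection in $\Pi$.

Fill space with independent such columns, average over a fixed lattice of periods parallel to $\Pi$, and take a weak limit point $\nu$ as $\Lambda$ grows. Then $\nu$ is periodic, is invariant and positive under the reflection in $\Pi$, and agrees with $\tilde\mu$ on the first slab. By reflection symmetry it has the same mean action as $\tilde\mu$. Its specific entropy is at least that of $\tilde\mu$, since specific entropy is affine and upper semicontinuous.

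By the variational principle \cite[Theorem 15.39]{Georgii}, the periodic Gibbs measures are exactly the periodic measures that maximize specific entropy minus mean action. Hence $\nu$ is a Gibbs measure. Forgetting the new variables completes the proof.
\end{proof}

For a coordinate mirror, Lemma~\ref{layers} shows that the measure given by Lemma~\ref{fold} is $\mu$ itself. So every periodic Gibbs measure is invariant and positive under all coordinate reflections. In particular it is translation invariant.

For a diagonal mirror, $\mu$ and the folded measure are therefore both translation invariant. They agree on every observable that can be translated into the slab. Since the slab is arbitrarily thick, $\mu$ is invariant and positive under this reflection too.\qed

\section{${\mathbb E}_2$ vs ${\mathbb R}_{1,1}$}

Consider the Gaussian field on ${\mathbb Z}^2$ with inverse propagator
\[
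M-\cos p_0-\cos p_1-b\cos p_0\cos p_1,\qquad0\le b<1,\quad M>2+b .
\]
The action of \cite{KPV} splits into four independent copies of the case $b=0$, living on sublattices of spacing $2a$.

This field is reflection positive. No bond crosses a coordinate mirror through sites. The coupling across a coordinate mirror between sites has the positive symbol $1+b\cos p$. The bonds crossing a diagonal mirror are ferromagnetic and join mirror images.

The integral over $p_0$ runs over a circle, so no arc at infinity arises. It gives
\[
\langle\phi(0,0)\phi(s,x)\rangle=\int_{-\pi}^\pi\frac{dp}{2\pi}\,\omega(p)\,e^{-E(p)|s|+ipx},
\]
where
\[
\cosh E=\frac{M-\cos p}{1+b\cos p},\qquad\omega=\frac1{(1+b\cos p)\sinh E}.
\]
The commutator at distance $R$ is therefore
\[
\Delta(u)=2i\int_{-\pi}^\pi\frac{dp}{2\pi}\,\omega(p)\cos(pR)\sin\bigl(E(p)u\bigr).
\]

First, exact commutativity fails. For $b=0$ the function $\Delta$ is entire. It is nonzero at $u=i(R+1)$, because $\sinh[(R+1)E]/\sinh E$ is a polynomial in $\cos p$ of degree exactly $R$. So $\Delta$ vanishes on no interval of time. In this sense the nonlocality pointed out in \cite{KPV} is present.

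Second, the estimate (\ref{bound}) with $d=1$, $n=2$ and $K=1$ can hold for all reflection positive states only if
\begin{equation}
(1-\delta)\cosh(E_0/2)\le1 .
\label{necessary}
\end{equation}
To see this, let $b\uparrow1$ and $M\downarrow3$. The dispersion law tends to $\sinh(E/2)=\tan(p/2)$, for which $E'(p)=\cosh(E/2)$. If (\ref{necessary}) fails, we can therefore choose $b$, $M$ and $p_*\in(0,\pi)$ with
\[
E_*=E(p_*)<E_0,\qquad v=E'(p_*)>1/(1-\delta).
\]
Take $\psi\in C_c^\infty(0,1-\delta)$ with $\psi(1/v)=1$, and put $f(u)=R^{-1}\psi(u/R)e^{-iE_*u}$. The right side of (\ref{bound}) then decays faster than every power of $R$.

On the other hand, let $\tilde\psi(k)=\int\psi(t)e^{ikt}dt$. Up to rapidly decreasing terms,
\[
\int f\Delta\,du=2\int_0^\pi\frac{dp}{2\pi}\,\omega(p)\cos(pR)\,\tilde\psi\bigl(R(E(p)-E_*)\bigr).
\]
The function $E$ is strictly increasing on $[0,\pi]$. The substitution $p=p_*+q/R$, dominated convergence and Fourier inversion give
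\[
R\,\Bigl|\int f\Delta\,du\Bigr|\longrightarrow\omega(p_*)/v>0 .
\]
This contradicts (\ref{bound}). The unboundedness of $\phi$ is immaterial: truncating it at $|\phi|=R$ changes $\Delta$ by $O(e^{-cR^2})$ and costs only a factor $R^2$ in (\ref{bound}).

By (\ref{necessary}), one cannot take $\delta\le0$ with any $E_0>0$, and one cannot remove the restriction on the energy with any $\delta<1$.

\section{Summary}

A reflection positive lattice theory can be rotated to Minkowski space at finite $a$, and we have shown that the result is causal to exponential accuracy. For energy transfers below $E_0/a$, interchanging two fields at distance $r$ and time separation at most $(1-\delta)r$ changes the smeared $n$-point function by at most $Ce^{-cr/a}$. The constants are universal. The statement covers Wilson's theory with any compact gauge group, at every coupling and in every translation-invariant phase, massive or not.

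One consequence concerns the order of the two operations discussed in \cite{KPV}. By the Corollary, the violation of causality is smaller than every power of $a$, so it still tends to zero after any field renormalization that grows like a power of $1/a$. One may thus rotate first and let $a\to0$ afterwards, along any trajectory of couplings. Whenever the renormalized real-time functions converge, their limit obeys local commutativity exactly. Lattice artifacts of order $a^2$ may shift energies and amplitudes, but they do not carry signals outside the light cone.

The result has limits. It does not prove that a continuum limit exists, and it does not cover lattice fermions. It concerns vectors created from the vacuum by finitely many fields, and is not a bound in operator norm. The threshold $E_0$ depends on $n$, $\delta$ and $K$, and we have not computed it. The theorem is therefore informative when the theory has excitations well below the cutoff, which is the regime in which the lattice is meant to describe Minkowski physics.

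\end{document}
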